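\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\SU}{\operatorname{SU}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
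\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{On the structure and existence of compact strong HKT manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact strong HKT manifold which is not hyper-K\"ahler, whatever its dimension and fundamental group, carries a canonical locally free isometric action of $(\HH^*)^r$ with $r\ge1$. In dimension $8$ we reduce the strong HKT condition to a linear equation for the $Q$-curvature of a transverse anti-self-dual metric, and we solve it. This gives necessary and sufficient conditions for existence, together with uniqueness up to scale. As applications, we construct compact simply connected strong HKT manifolds with non-parallel torsion in every dimension $4n\ge8$ and with any second Betti number, and we find all the rational homotopy types of the simply connected non-hyper-K\"ahler ones in dimension $8$. The soliton potential of our examples is not constant, which corrects a statement in the literature.
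\end{abstract}

\maketitle

\section{Introduction}

The Levi-Civita connection of a Hermitian manifold preserves the complex structure only when the metric is K\"ahler. In general one may use instead the \emph{Bismut connection} \cite{Bi}, which is Hermitian and whose torsion is a $3$-form $H$. A hyper-Hermitian manifold $(M^{4n},I,J,K,g)$ is called \emph{HKT} if its three complex structures have the same Bismut connection, and \emph{strong HKT} if moreover $dH=0$. These structures arose as the target geometries of $(4,0)$-supersymmetric sigma models \cite{HP}. The case $H=0$ is hyper-K\"ahler geometry. The basic examples with $H\neq0$ are hypercomplex Lie groups \cite{Jo} with bi-invariant metrics, such as $S^1\times\SU(2)$ and $\SU(3)$.

A compact strong HKT manifold is a steady generalized Ricci soliton. Its soliton potential $f$ and its Lee form $\theta$ determine a Bismut parallel vector field $V=\frac12(\theta^\sharp-\grad f)$, which vanishes only in the hyper-K\"ahler case. Brienza, Fino, Grantcharov and Verbitsky \cite{BFGV} proved that if $M$ is simply connected, $8$-dimensional and not hyper-K\"ahler, then $V,IV,JV,KV$ span the Lie algebra $\mathfrak u(1)\oplus\mathfrak{su}(2)$ and $M$ is a Hopf fibration over a $4$-orbifold. In higher dimension these fields are known to span either this algebra or an abelian one, provided that their span is involutive \cite{BFGV,KS} or that the holonomy is large enough \cite{P1,P2}. Kennon and Streets record the conjecture that the abelian case never occurs \cite[Remark 4.4]{KS}.

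\begin{question}\label{q:1}
Does every compact strong HKT manifold which is not hyper-K\"ahler have a locally free $\mathfrak u(1)\oplus\mathfrak{su}(2)$ symmetry?
\end{question}

Examples are scarce. When $H$ is Bismut parallel, $M$ is locally the product of a hyper-K\"ahler manifold and a Lie group \cite{BFGV}, and the compact examples known so far are of this kind (see the introductions of \cite{P2,BS}). In dimension $8$, Papadopoulos \cite{P2} assumed that the symmetry integrates to a suitable free action with simply connected quotient. He found that, apart from local products, the quotient is anti-self-dual with positive scalar curvature and $M$ is diffeomorphic to $\SU(3)$. The following question remained open; its first part is asked in \cite{P2}.

\begin{question}\label{q:2}
Is there a compact strong HKT manifold which is not locally the product of a hyper-K\"ahler manifold and a Lie group? Which compact hypercomplex $8$-manifolds admit a strong HKT metric?
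\end{question}

After some preliminaries in Section \ref{s:2}, we answer Question \ref{q:1} affirmatively in Section \ref{s:3}, with no further hypothesis. The Obata derivative of $V$ turns out to be symmetric and Bismut parallel. Each of its non-zero eigenvalues produces a copy of $\mathfrak u(1)\oplus\mathfrak{su}(2)$, and its kernel is tangent to a foliation with hyper-K\"ahler leaves (Theorem \ref{t:structure}). This proves the conjecture above and extends the fibration theorem of \cite{BFGV} to all dimensions and fundamental groups.

In Section \ref{s:4} we turn to dimension $8$. The key observation is that $dH=0$ becomes the equation $Q=|F|^2$, where $Q$ is the $Q$-curvature of a transverse anti-self-dual metric and $F$ is a multiple of the Obata Ricci form. This equation is linear in the conformal factor. In Section \ref{s:5} we solve it and prove that the solution has positive scalar curvature, which is what makes the HKT metric positive definite. The leaves need not be closed.

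In Section \ref{s:6} we deduce the classification (Theorem \ref{t:main}). A compact hypercomplex $8$-manifold with $b_1=0$ has a non-hyper-K\"ahler strong HKT metric if and only if it has an HKT metric, it has an isometric Euler field, and one characteristic number vanishes. The metric is then unique up to scale.

In Section \ref{s:7} we answer the first part of Question \ref{q:2}. For all $n\ge2$ and $\ell\geq0$ we construct a compact simply connected strong HKT $4n$-manifold with $b_2=\ell$ which has non-parallel torsion and is not a product of HKT manifolds (Theorem \ref{t:examples}). We also show that the rational homotopy types of compact simply connected non-hyper-K\"ahler strong HKT $8$-manifolds are exactly those of $S^3\times S^5$ and of $S^3\times\#_\ell(S^2\times S^3)$, $\ell\geq1$. In our examples $f$ is not constant. This contradicts the second statement of \cite[Theorem 5.4]{BFGV}, and Remark \ref{r:sign} locates the sign error responsible. We use nothing from that theorem.

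\section{Some remarks on Bismut parallel vector fields}\label{s:2}

All manifolds are connected. We write $(I_1,I_2,I_3)=(I,J,K)$, and $(i,j,k)$ always denotes a cyclic permutation of $(1,2,3)$. Let $\omega_i=g(I_i\cdot,\cdot)$. The metric is HKT when
\[
H=d\omega_i(I_i\cdot,I_i\cdot,I_i\cdot)
\]
does not depend on $i$. Equivalently $\partial\Omega=0$, where $\Omega=\omega_2+\ii\,\omega_3$ and $\partial$ refers to $I_1$ \cite{GP}. The form $H$ has type $(2,1)+(1,2)$ for each $I_i$. The Bismut connection is $\nabla=\nabla^{LC}+\frac12T$, where $g(T(X,Y),Z)=H(X,Y,Z)$, and we put $T_X=T(X,\cdot)$. The Lee form is defined by $d\omega_i^{2n-1}=\theta\wedge\omega_i^{2n-1}$.

We denote by $D$ the Obata connection, which is torsion-free and satisfies $DI_i=0$, and by $DX$ the endomorphism $Y\mapsto D_YX$. For an orthonormal coframe, the forms $e^{a_1}\wedge\dots\wedge e^{a_p}$ with increasing indices are orthonormal. For endomorphisms, $\langle B,C\rangle=\tr(B^*C)$. Finally $\Delta=\dv\grad$. We shall use the standard formulas
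\begin{gather}
d\phi=\sum_a e^a\wedge\nabla_{e_a}\phi+\sum_a\iota_{e_a}H\wedge\iota_{e_a}\phi,\label{e:d}\\
\langle T_X,I_i\rangle=2\langle\iota_XH,\omega_i\rangle=2\theta(I_iX),\qquad D\vol_g=2\theta\otimes\vol_g,\label{e:lee}\\
\cL_XI_i=[I_i,DX],\qquad \cL_{I_iX}I_i=I_i\,\cL_XI_i.\label{e:lie}
\end{gather}
The formula for $D\vol_g$ holds because $D$ preserves the real line spanned by $\Omega^n$, while \eqref{e:d} gives $d\Omega^n=\theta\wedge\Omega^n$. A vector field is \emph{triholomorphic} if it preserves $I_1,I_2,I_3$.

We recall the following result, which builds on \cite{GFJS,ABLS}.

\begin{proposition}[{\cite[Propositions 2.3 and 2.6]{BFGV}, \cite[Theorem 4.2]{KS}}]\label{p:V}
On a compact strong HKT manifold there is a function $f$ such that $V=\frac12(\theta^\sharp-\grad f)$ is $\nabla$-parallel. The field $V$ is triholomorphic, and it vanishes if and only if $g$ is hyper-K\"ahler.
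\end{proposition}

A parallel exact $1$-form on a compact manifold is zero, so this property determines $f$ up to a constant. If $\nabla H=0$, then $\theta$ is parallel and $f$ is constant. We write $V_i=I_iV$, and we let $\fp$ be the space of $\nabla$-parallel vector fields.

\begin{lemma}\label{l:p}
Let $M$ be a compact strong HKT manifold and let $X\in\fp$.
\begin{enumerate}
\item $X$ is Killing, and $\cL_X=\nabla_X-T_X$ maps parallel tensors to parallel tensors. In particular $\fp$ is a Lie algebra, on which $g([X,Y],Z)=-H(X,Y,Z)$.
\item $Xf=0$ and $\langle T_X,I_i\rangle=-4g(X,V_i)$.
\item $|\cL_XI_i|^2=8\,g([X,I_iX],V_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is well known; see for instance \cite{P1}. A vector field is parallel exactly when it is Killing and $dX^\flat=\iota_XH$. Then $\cL_XH=0$, so the flow of $X$ preserves $\nabla$. The formula for $\cL_X$ is the definition of the torsion.

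(2) The function
\begin{equation}\label{e:trace}
\langle\cL_XI_j,I_k\rangle=-\langle[T_X,I_j],I_k\rangle=-2\langle T_X,I_i\rangle=-4\theta(I_iX)
\end{equation}
is constant by (1). Hence $\theta$ is constant on every element of $\fp$. So $Xf=\theta(X)-2g(V,X)$ is constant, and it vanishes by compactness. Thus $\theta=2V^\flat$ on $\fp$, and \eqref{e:lee} gives the formula.

(3) For $X,Y\in\fp$ we have $[\cL_X,T_Y]=T_{[X,Y]}$. Since $\nabla_X=\cL_X+T_X$, the curvature of $\nabla$ is
\[
R(X,Y)=T_{[X,Y]}+[T_X,T_Y].
\]
It lies in $\mathfrak{sp}(n)$, so it is orthogonal to $I=I_i$. Take $Y=IX$ and $B=\cL_XI=[I,T_X]$. By \eqref{e:lie}, $[I,T_{IX}]=IB=\frac12[I,B]$. Therefore
\[
\langle[T_X,T_{IX}],I\rangle=-\tfrac12\langle T_X,[I,B]\rangle=\tfrac12|B|^2 .
\]
By (2), $\langle T_{[X,IX]},I\rangle=-4g([X,IX],V_i)$. The sum of the two terms is zero.
\end{proof}

\section{Euler fields of strong HKT manifolds}\label{s:3}

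\begin{theorem}\label{t:structure}
Let $M^{4n}$ be a compact strong HKT manifold. Then $A=DV$ is symmetric and $\nabla$-parallel, and it commutes with the $I_i$. Let
\[
TM=E_0\oplus E_1\oplus\dots\oplus E_r
\]
be its eigenbundle decomposition, where $E_0=\ker A$ may be zero. Denote by $\pi_p$ the projections and by $\lambda_p$ the eigenvalues, and put $\xi^p=\pi_pV/(2\lambda_p)$ for $p\geq1$. Then:
\begin{enumerate}
\item $\lambda_p\operatorname{rk}E_p=-4|\pi_pV|^2$ for all $p\geq0$. In particular $\pi_0V=0$, and $r=0$ if and only if $M$ is hyper-K\"ahler.
\item Each $\xi^p$ is nowhere zero, parallel and triholomorphic, and $D\xi^p=\frac12\pi_p$.
\item The fields $\xi^p,I_i\xi^p$ generate a locally free isometric action of $(\HH^*)^r$, with
\[
[I_i\xi^p,I_j\xi^p]=-I_k\xi^p,\qquad\cL_{I_i\xi^p}I_j=-I_k\pi_p.
\]
\item $T(E_0,E_0)=0$. Hence $E_0$ is tangent to a totally geodesic foliation with hyper-K\"ahler leaves.
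\end{enumerate}
\end{theorem}

\begin{proof}
Let $X\in\fp$ be triholomorphic. By \eqref{e:lie}, $DX$ commutes with the $I_i$, and
\begin{equation}\label{e:rot}
\cL_{I_iX}I_i=0,\qquad\cL_{I_iX}I_j=-\cL_{I_jX}I_i=-2I_k\,DX.
\end{equation}
By Lemma \ref{l:p}(1), $I_k\,DX$ is skew-symmetric and parallel. So $DX$ is symmetric and parallel. Applying \eqref{e:trace} to $I_iX$ gives
\begin{equation}\label{e:trDX}
\tr DX=-4g(V,X).
\end{equation}
All this applies to $X=V$. Put $X_m=A^mV\in\fp$.

\emph{Step 1: $\cL_{V_i}A=0$.} As $V$ is triholomorphic, $[V,V_i]=0$. Then \eqref{e:rot} gives
\begin{equation}\label{e:VV}
[V_i,V_j]=-2I_kX_1.
\end{equation}
By Lemma \ref{l:p} and the Jacobi identity,
\[
\sum_i|\cL_{X_1}I_i|^2=8\sum_i g\big(X_1,[I_iX_1,V_i]\big)=-4\sum_i g\big(X_1,[[V_j,V_k],V_i]\big)=0.
\]
So $X_1$ is triholomorphic, and $\cL_{[V_i,V_j]}I_k=0$. Expanding with \eqref{e:rot},
\[
0=\cL_{V_i}(-2I_iA)-\cL_{V_j}(2I_jA)=-2\big(I_i\,\cL_{V_i}A+I_j\,\cL_{V_j}A\big).
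\]
The three endomorphisms $I_i\,\cL_{V_i}A$ are pairwise opposite, so they vanish.

\emph{Step 2: $DX_m=A^{m+1}$ and $\cL_{I_iX_m}A=0$ for all $m\geq0$.} The case $m=0$ is Step 1. Assume the claim for $m$, so that $X_m$ is triholomorphic. By Step 1, $[V_i,I_jX_m]=-2I_kX_{m+1}$. Hence
\[
\cL_{I_kX_{m+1}}=-\tfrac12[\cL_{V_i},\cL_{I_jX_m}].
\]
This operator annihilates $A$. By \eqref{e:rot} it annihilates $I_k$ and maps $I_i$ to $-2I_jA^{m+2}$. The first of these two facts and \eqref{e:lie} show that $X_{m+1}$ is triholomorphic. The second and \eqref{e:rot} then give $DX_{m+1}=A^{m+2}$.

\emph{Step 3: statements (1)--(3).} Each $\pi_p$ is a polynomial in $A$ with constant coefficients. So $D(\pi_pV)=\lambda_p\pi_p$ by Step 2, and $\pi_pV\in\fp$ is triholomorphic. Formula \eqref{e:trDX} now gives (1), and (2) follows. Since $D$ is torsion-free, for $L,L'\in\{\Id,I_1,I_2,I_3\}$ we get
\[
[L\xi^p,L'\xi^q]=\tfrac12\delta_{pq}(L'L-LL')\xi^p .
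\]
These fields are Killing and pointwise independent. Together with \eqref{e:rot}, this proves (3).

\emph{Step 4: statement (4).} Put $E'=E_0^\perp$ and $\Omega_p=\Omega(\pi_p\cdot,\cdot)$. For $p\ge1$ the field $I_1\xi^p$ preserves $I_1$, and $\cL_{I_1\xi^p}\Omega=\ii\,\Omega_p$. Hence the parallel forms $\Omega'=\sum_{p\geq1}\Omega_p$ and $\Omega_0=\Omega-\Omega'$ are $\partial$-closed. For $X,Y\in E_0^{1,0}$ and $Z\in (E')^{1,0}$, formula \eqref{e:d} gives
\[
0=d\Omega'(X,Y,Z)=\Omega'(T(X,Y),Z).
\]
Since $H$ has no $(3,0)$ part, $T(X,Y)$ is of type $(1,0)$. So it has no component in $E'$. The same argument applies to $I_2$ and $I_3$. Thus for $Z\in E'$ the restriction of $\iota_ZH$ to $E_0$ is of type $(1,1)$ for every $I_i$, and in particular it is orthogonal to $\omega_1$. Using $\Omega_0$, we get the same conclusion with $E_0$ and $E'$ exchanged.

Put $\psi=\omega_1(\pi_0\cdot,\cdot)$ and $\Phi=\frac12\psi\wedge\psi$. By the last paragraph, \eqref{e:lee} and $\pi_0V=0$, for every $X$ we have
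\[
\langle\iota_XH,\psi\rangle=df(I_1\pi_0X),\qquad\text{and hence}\qquad\langle H,\iota_X\Phi\rangle=-df(\pi_0X).
\]
Now pair the equation $dH=0$, written as in \eqref{e:d}, with the parallel form $\Phi$. We use a frame adapted to $E_0\oplus E'$. The first sum contributes $-\dv(\pi_0\grad f)$. If $\beta_a$ is the restriction of $\iota_{e_a}H$ to $E_0$, the second sum contributes
\[
\sum_a\Big(\langle\beta_a,\psi\rangle^2-\langle\beta_a,\beta_a(I_1\cdot,I_1\cdot)\rangle\Big)
=|\pi_0\grad f|^2-\big|H|_{E_0}\big|^2-\sum_{e_a\in E'}|\beta_a|^2.
\]
For the terms with $e_a\in E_0$ we used the type condition
\[
H(X,Y,Z)=H(I_1X,I_1Y,Z)+H(I_1X,Y,I_1Z)+H(X,I_1Y,I_1Z).
\]
Therefore
\[
\dv(e^{-f}\pi_0\grad f)=-e^{-f}\Big(\big|H|_{E_0}\big|^2+\sum_{e_a\in E'}|\beta_a|^2\Big).
\]
Integration over $M$ gives $T(E_0,E_0)=0$. So $\nabla^{LC}_XY=\nabla_XY$ for sections $X,Y$ of $E_0$, and (4) follows.
\end{proof}

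On Joyce's Lie groups, fields like the $\xi^p$ were used in \cite{So,BFoG} to study the Obata holonomy. The integration in Step 4 is a partial-trace version of the vanishing argument of \cite{IP}.

\begin{corollary}\label{c:fibration}
Let $M^{4n}$ be a compact strong HKT manifold which is not hyper-K\"ahler.
\begin{enumerate}
\item The span of $V,V_1,V_2,V_3$ is involutive if and only if $r=1$, and then these fields span $\mathfrak u(1)\oplus\mathfrak{su}(2)$.
\item $M$ has a locally free isometric action of $S^1\times\SU(2)$. Hence it fibres over a compact $(4n-4)$-orbifold, with fibres finite quotients of $S^1\times S^3$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{e:VV}, the span is involutive exactly when it contains $AV=\sum\lambda_p\pi_pV$, that is, when $r=1$. For (2) we argue as in \cite[Section 6]{BFGV}. The closure of the flow of $\xi^1$ is a torus of isometries, which commutes with the $\SU(2)$ generated by the $I_i\xi^1$. In its Lie algebra choose a generator of a circle close to $\xi^1$. It is still pointwise independent of the $I_i\xi^1$.
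\end{proof}

\begin{definition}
A vector field $\xi$ on a hypercomplex manifold is an \emph{Euler field} if $D\xi=\frac12\Id$. It is \emph{isometric} if it is Killing for some Riemannian metric. A strong HKT metric on a compact manifold is \emph{conical} if $r=1$ and $E_0=0$. In this case $\xi^1$ is an isometric Euler field.
\end{definition}

\begin{corollary}\label{c:tri}
A compact strong HKT $8$-manifold is hyper-K\"ahler, or conical, or locally the product of $\R\times S^3$ with either $\R\times S^3$ or a hyper-K\"ahler $4$-manifold. In the last case $b_1(M)>0$.
\end{corollary}

\begin{proof}
If $M$ is neither hyper-K\"ahler nor conical, then $TM$ is the sum of two eigenbundles $E$ of rank $4$. Each satisfies $T(E,E)\subset E$, by statements (3) and (4) of Theorem \ref{t:structure}. So $H$ has no mixed components, and the splitting is parallel for $\nabla^{LC}$. The factors are described by the same two statements. Finally $d(\xi^1)^\flat=\iota_{\xi^1}H=0$, and a closed $1$-form without zeros is not exact.
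\end{proof}

\section{Hypercomplex $8$-manifolds with an Euler field}\label{s:4}

Let $M^8$ be a compact hypercomplex manifold with an isometric Euler field $\xi$. The field has no zeros, because $\frac12\Id$ is not skew-symmetric for any metric. It is the only Euler field. Indeed, if $\xi+Y$ is another one, then $[\xi,Y]=-\frac12Y$. So $\xi|Y|^2=-|Y|^2$ in a $\xi$-invariant metric, and integration gives $Y=0$.

Put $\xi_0=\xi$ and $\xi_i=I_i\xi$. These fields span a foliation $\cF$. The field $\xi_0$ is triholomorphic, and
\begin{equation}\label{e:euler}
[\xi_0,\xi_i]=0,\quad[\xi_i,\xi_j]=-\xi_k,\quad\cL_{\xi_i}I_i=0,\quad\cL_{\xi_i}I_j=-\cL_{\xi_j}I_i=-I_k.
\end{equation}
The closure of the flow of $\xi$ and the $\SU(2)$ generated by the $\xi_i$ commute. Together they generate a compact group $G$, which preserves $D$. A function is \emph{basic} if it is $G$-invariant, or equivalently constant along $\cF$. A form is \emph{horizontal} if it is annihilated by contraction with $\cF$.

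The next definition encodes Joyce's twisted bundle construction \cite{Jo} without reference to a quotient. Proposition \ref{p:hopf} is a form, suited to our purposes, of that construction and of its converse in \cite{PPS}.

\begin{definition}
A \emph{Hopf structure} on a compact $8$-manifold consists of $1$-forms $\alpha_0,\dots,\alpha_3$ and $2$-forms $\sigma_1,\sigma_2,\sigma_3$ with the following two properties. First, the $\alpha_a$ extend locally to a coframe $\alpha_0,\dots,\alpha_3,e^1,\dots,e^4$ in which
\[
\sigma_1=e^{12}+e^{34},\qquad\sigma_2=e^{13}+e^{42},\qquad\sigma_3=e^{14}+e^{23}.
\]
Second,
\begin{equation}\label{e:hopf}
d\alpha_0=F,\qquad d\alpha_i=\alpha_j\wedge\alpha_k+\beta_i,\qquad d\sigma_i=\alpha_j\wedge\sigma_k-\alpha_k\wedge\sigma_j,
\end{equation}
with $\beta_i=\kappa\sigma_i+\eta_i$. Here $\kappa$ is a function, and $F,\eta_i$ are anti-self-dual $2$-forms in $e^1,\dots,e^4$.
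\end{definition}

We write $h=\sum(e^a)^2$, $\vol_h=e^{1234}$, $\hat g=\sum\alpha_a^2+h$ and $\mu=\alpha_{0123}\wedge\vol_h$, where multiple indices denote wedge products. Let $\xi_a$ be the vector fields dual to the $\alpha_a$ under $\hat g$. Let $I_i$ be the almost complex structure whose fundamental form for $\hat g$ is $\alpha_{0i}+\alpha_{jk}+\sigma_i$.

\begin{proposition}\label{p:hopf}
For a Hopf structure the $I_i$ are integrable, $\xi_0$ is an isometric Euler field, and $D\mu=-4\alpha_0\otimes\mu$.

Conversely, let $M^8$ be a compact hypercomplex manifold with an isometric Euler field. Then every positive $G$-invariant volume form $\mu$ comes from a unique Hopf structure inducing the $I_i$. Replacing $\mu$ by $e^{4u}\mu$ replaces $\alpha_0$ by $\alpha_0-du$ and $h$ by $e^{2u}h$, and it does not change $F$.
\end{proposition}

\begin{proof}
We start with a computation. Suppose that $F$ is anti-self-dual, but allow arbitrary horizontal $2$-forms $\beta_i$ in \eqref{e:hopf}, and add a horizontal $3$-form $\tau_i$ to the right-hand side of the equation for $d\sigma_i$. Put
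\[
\zeta_1=\alpha_0+\ii\,\alpha_1,\quad\zeta_2=\alpha_2+\ii\,\alpha_3,\quad\sigma=\sigma_2+\ii\,\sigma_3,\quad\Theta=\zeta_1\wedge\zeta_2\wedge\sigma.
\]
Then $\Theta$ has type $(4,0)$ for $I_1$, and $\Theta\wedge\overline\Theta=16\mu$. With $\beta=\beta_2+\ii\,\beta_3$ and $\tau=\tau_2+\ii\,\tau_3$ we have
\begin{gather*}
d\zeta_1=F+\ii(\alpha_{23}+\beta_1),\qquad d\zeta_2=\ii\,\alpha_1\wedge\zeta_2+\beta,\\
d\sigma=\ii(\alpha_1\wedge\sigma-\zeta_2\wedge\sigma_1)+\tau .
\end{gather*}
Since $\ii\,\alpha_1\wedge\Theta=-\alpha_0\wedge\Theta$, it follows that
\[
d\Theta+2\alpha_0\wedge\Theta=\ii\,\zeta_2\wedge\beta_1\wedge\sigma-\zeta_1\wedge\beta\wedge\sigma+\zeta_1\wedge\zeta_2\wedge\tau.
\]
The three terms on the right can only vanish separately. So the equation
\begin{equation}\label{e:Theta}
d\Theta=-2\alpha_0\wedge\Theta
\end{equation}
and its two cyclic analogues hold if and only if all $\tau_i=0$ and the self-dual part of $\beta_i$ is $\kappa\sigma_i$ for a single function $\kappa$.

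For a Hopf structure, \eqref{e:Theta} and its analogues show that the $I_i$ are integrable. The Obata connection preserves the real line spanned by $\Theta$. So $D\Theta=-2\alpha_0\otimes\Theta$, and hence $D\mu=-4\alpha_0\otimes\mu$. By Cartan's formula, the $\xi_a$ preserve $\hat g$, the field $\xi_0$ is triholomorphic, and $\cL_{\xi_1}I_2=-I_3$. By \eqref{e:lie}, $D\xi_0=\frac12\Id$.

For the converse, define the $G$-invariant form $\alpha_0$ by $D\mu=-4\alpha_0\otimes\mu$. From
\[
0=\cL_{\xi_a}\mu=D_{\xi_a}\mu+\tr(D\xi_a)\mu
\]
we get $\alpha_0(\xi_0)=1$ and $\alpha_0(\xi_i)=0$. Put $\alpha_i=-\alpha_0\circ I_i$. The common kernel of the $\alpha_a$ is a quaternionic line, so it has a unique hyper-Hermitian metric $h$ with $\mu=\alpha_{0123}\wedge\vol_h$. Put $\sigma_i=h(I_i\cdot,\cdot)$. All these choices are forced, which gives uniqueness and the transformation law.

The form $F=d\alpha_0$ is horizontal, since $\alpha_0$ is invariant. It is a multiple of the Obata Ricci form, which has type $(1,1)$ for every $I_i$ \cite[Proposition 4.3]{BFGV}. So $F$ is anti-self-dual. The Lie derivatives of the $\alpha_i$ and $\sigma_i$ along $\cF$ are read off from \eqref{e:euler}, and Cartan's formula then shows that the $\beta_i$ and $\tau_i$ are horizontal. Finally $\Theta\wedge\overline\Theta=16\mu$ gives $D\Theta=-2\alpha_0\otimes\Theta$. Hence \eqref{e:Theta} holds, and so do its analogues.
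\end{proof}

The tensor $h$ is a transverse metric for $\cF$. On a local leaf space, the $\alpha_i$ define a metric connection on $\Lambda^+$, and the last equation in \eqref{e:hopf} says that it is torsion-free. This property characterizes the Levi-Civita connection. Hence $\beta_i$ is the image of $\sigma_i$ under the curvature operator of $h$. The usual block decomposition of that operator \cite[Chapters 1 and 13]{Be} gives
\begin{equation}\label{e:curv}
W^+=0,\qquad\kappa=\frac s{12},\qquad\sum_i|\eta_i|^2=\tfrac12|\Ric_0|^2,
\end{equation}
where $s$ is the scalar curvature and $\Ric_0$ is the trace-free Ricci tensor of $h$. In the same way, the equations for $d\alpha_i$ and $d\sigma_i$ hold on the frame bundle of $\Lambda^+$ of any anti-self-dual $4$-manifold.

We recall that the $Q$-curvature and the Paneitz operator of $h$ are
\[
Q=-\tfrac16\Delta s+\tfrac1{24}s^2-\tfrac12|\Ric_0|^2,\qquad Pu=\Delta^2u-\dv(U\grad u),\qquad U=\tfrac16s\,h-2\Ric_0 .
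\]
For $\tilde h=e^{2u}h$ they satisfy (see \cite{BO,Gu})
\begin{equation}\label{e:conf}
e^{4u}\tilde Q=Q+Pu,\qquad e^{4u}\tilde P=P,\qquad e^{2u}\tilde s=s-6\Delta u-6|du|^2 .
\end{equation}

From now on, functions are integrated over $M$ against $\mu$. If $\gamma$ is a $G$-invariant horizontal $3$-form, then $d(\alpha_{0123}\wedge\gamma)=\alpha_{0123}\wedge d\gamma$. So transverse integration by parts is valid for invariant tensors. Moreover, on basic functions $\Delta$ and $P$ agree with the $G$-invariant self-adjoint elliptic operators $\Delta_{\hat g}$ and $\Delta_{\hat g}^2-\dv_{\hat g}(U\grad\,\cdot\,)$ on $M$, which we denote by the same letters. By \eqref{e:conf}, the number
\begin{equation}\label{e:inv}
\cI(M)=\int(Q-|F|^2)=\int_M\alpha_{0123}\wedge\sum_{a=0}^3d\alpha_a\wedge d\alpha_a
\end{equation}
depends only on the hypercomplex structure.

\begin{proposition}\label{p:Q}
Fix a Hopf structure and a positive basic function $\rho$. The metric $g=\sum\alpha_a^2+\rho h$ is HKT if and only if $\rho=s/6$. In that case $\nabla\xi_0=0$, $\theta=-2\alpha_0+d\log s$, and
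\[
dH=(Q-|F|^2)\vol_h .
\]
\end{proposition}

\begin{proof}
We have $\omega_1=\alpha_{01}+\alpha_{23}+\rho\sigma_1$, so
\[
d\omega_1=\alpha_1\wedge F-\alpha_0\wedge(\alpha_{23}+\beta_1)+\alpha_3\wedge(\beta_2-\rho\sigma_2)-\alpha_2\wedge(\beta_3-\rho\sigma_3)+d\rho\wedge\sigma_1.
\]
Composition with $I_1$ maps $(\alpha_0,\alpha_1,\alpha_2,\alpha_3)$ to $(-\alpha_1,\alpha_0,-\alpha_3,\alpha_2)$. It changes the signs of $\sigma_2,\sigma_3$, fixes $\sigma_1,F,\eta_i$, and maps $d\rho\wedge\sigma_1$ to $-*_hd\rho$. So the torsion of $(g,I_1)$ is $H+(\rho-2\kappa)(\alpha_2\wedge\sigma_2+\alpha_3\wedge\sigma_3)$, where
\begin{equation}\label{e:H}
H=\alpha_0\wedge F+\alpha_{123}+\sum_i\alpha_i\wedge\beta_i-*_hd\rho .
\end{equation}
The other two torsions follow by cyclic permutation. The three agree exactly when $\rho=2\kappa=s/6$.

In that case $\xi_0$ is Killing and $d\alpha_0=\iota_{\xi_0}H$, so $\xi_0$ is parallel. The formula for $\theta$ follows from \eqref{e:lee}, because $\vol_g=\rho^2\mu$. The identity $d^2\alpha_i=0$ reads $d\beta_i=\alpha_j\wedge\beta_k-\alpha_k\wedge\beta_j$. Using it, we obtain
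\[
dH=F\wedge F+\sum_i\beta_i\wedge\beta_i-d*_hd\rho=\Big(-|F|^2+6\kappa^2-\sum_i|\eta_i|^2-\tfrac16\Delta s\Big)\vol_h .
\]
We conclude by \eqref{e:curv}.
\end{proof}

\begin{lemma}\label{l:positive}
Let $M^8$ be a compact hypercomplex manifold with an isometric Euler field. If $M$ admits an HKT metric, then it has a Hopf structure with $s>0$.
\end{lemma}

\begin{proof}
Start with any Hopf structure. The first eigenfunction $e^u$ of $-6\Delta+s$ is positive, and it is basic because the eigenvalue is simple. By \eqref{e:conf}, after the corresponding conformal change, $\kappa$ is everywhere positive, everywhere zero or everywhere negative.

Let $g'$ be an HKT metric with $(2,0)$-form $\Omega$. In the notation of the proof of Proposition \ref{p:hopf}, we have $\partial\zeta_2=\frac12\zeta_1\wedge\zeta_2+\kappa\sigma$ and $d\overline\Theta=-\zeta_1\wedge\overline\Theta$. As $\partial\Omega=0$,
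\[
d(\zeta_2\wedge\Omega\wedge\overline\Theta)=\big(\kappa\sigma-\tfrac12\zeta_1\wedge\zeta_2\big)\wedge\Omega\wedge\overline\Theta=16\big(\kappa\,g'(\xi_0,\xi_0)-\tfrac12g'(e_1,e_1)\big)\mu .
\]
The integral is zero, so $\kappa$ is positive.
\end{proof}

\section{The transverse $Q$-curvature equation}\label{s:5}

In this section $M$ has a Hopf structure with $s>0$. For closed $4$-manifolds with $s>0$ and $\int Q\geq0$, Gursky \cite{Gu} proved that $\ker P=\R$, and conformal metrics with both curvatures positive come from \cite{CGY}. Our leaf space may be singular or non-Hausdorff, and we need the sign of the scalar curvature of one particular solution. We therefore give a direct proof. The first lemma is Gursky's estimate.

\begin{lemma}\label{l:kernel}
If $s>0$ and $Q\ge0$, then $\int uPu\geq\frac13\int(\Delta u)^2$ for every basic $u$.
\end{lemma}

\begin{proof}
Put $a=\int(\Delta u)^2$, $b=\int s|du|^2$ and $x=\int\Ric_0(du,du)$. The condition $Q\geq0$ says that $3|\Ric_0|^2\le-\Delta s+s^2/4$. Hence
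\[
2\Ric_0(du,du)\le\sqrt3\,|\Ric_0||du|^2\le\Big(\frac{3|\Ric_0|^2}{s}+\frac s4\Big)|du|^2\le\Big(-\frac{\Delta s}{s}+\frac s2\Big)|du|^2 .
\]
Integration by parts and Bochner's formula give
\[
-\int\frac{\Delta s}{s}|du|^2=\int\big(2\operatorname{Hess}u\,(du,d\log s)-|du|^2|d\log s|^2\big)\le\int|\operatorname{Hess}u|^2=a-x-\frac b4 .
\]
So $3x\le a+b/4$, and $\int uPu=a+b/6-2x\geq a/3$.
\end{proof}

\begin{theorem}\label{t:Q}
Assume $s>0$, and let $\nu\geq0$ be a smooth basic function with $\int\nu=\int Q$. Then the equation
\[
Pu+Q=\nu
\]
has a smooth basic solution, unique up to an additive constant. The metric $e^{2u}h$ has positive scalar curvature.
\end{theorem}

\begin{proof}
Let $\cC$ be the set of $G$-invariant $u\in W^{1,2}(M)$ with $\int u=0$ and
\[
\tfrac s6-\Delta u-|du|^2\ge0
\]
in the sense of distributions. This set contains $0$, and it is closed and convex. Testing with the constant $1$ shows that it is bounded. So $\cC$ is weakly compact. Put $\cE(u)=Pu+Q-\nu$. This map is affine and weakly continuous, so $\cE(\cC)$ is a compact convex set of distributions in the weak-$*$ topology. We claim that it contains $0$.

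Suppose not. By the Hahn--Banach theorem there is a smooth function $\phi$ with
\begin{equation}\label{e:sep}
\cE(u)[\phi]>0\qquad\text{for all }u\in\cC .
\end{equation}
Each $\cE(u)$ is $G$-invariant and annihilates constants. We may therefore assume that $\phi$ is basic and that $\min\phi=0$.

For each integer $m\geq1$ choose a smooth basic function $w_m\geq0$, not identically zero, which vanishes where $\phi\geq1/m$. Solve $(-\Delta+s/6)v_m=w_m$. The solution is basic by uniqueness and positive by the maximum principle. Let $u_m$ be $\log v_m$ minus its mean value. By \eqref{e:conf}, the metric $e^{2u_m}h$ has non-negative scalar curvature, so $u_m\in\cC$. On $\{\phi>1/m\}$ this metric is scalar-flat, and therefore has non-positive $Q$-curvature. Hence $\cE(u_m)\le0$ there. A subsequence converges weakly to some $u\in\cC$, and
\begin{equation}\label{e:neg}
\cE(u)\le0\quad\text{on the open set }\{\phi>0\}.
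\end{equation}

The distribution $\mathfrak m=s/6-\Delta u$ is non-negative, so it is a finite measure. For smooth $\psi$ we have
\[
\cE(u)[\psi]=-\int\Delta\psi\,d\mathfrak m+\int\Big(U(du,d\psi)+\big(\tfrac16\Delta s+Q-\nu\big)\psi\Big).
\]
The second integral is continuous in the $C^1$ norm of $\psi$. Choose a smooth $\chi\geq0$ with $\chi(t)=0$ for $t\le1$ and $\chi(t)=t$ for $t\ge2$, and put $\phi_\varepsilon=\varepsilon\chi(\phi/\varepsilon)$. Since $\phi\geq0$, we have $|d\phi|^2\le C\phi$. Consequently $\phi_\varepsilon\to\phi$ in $C^1$ as $\varepsilon\to0$, and the functions
\[
\Delta\phi_\varepsilon=\chi'(\phi/\varepsilon)\Delta\phi+\varepsilon^{-1}\chi''(\phi/\varepsilon)|d\phi|^2
\]
are uniformly bounded. They converge pointwise to $\Delta\phi$ on $\{\phi>0\}$, and they vanish on $\{\phi=0\}$. By \eqref{e:neg} and dominated convergence,
\[
0\ge\lim_{\varepsilon\to0}\cE(u)[\phi_\varepsilon]=\cE(u)[\phi]+\int_{\{\phi=0\}}\Delta\phi\,d\mathfrak m\ge\cE(u)[\phi].
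\]
The last step holds because $\Delta\phi\geq0$ at minimum points of $\phi$. This contradicts \eqref{e:sep} and proves the claim.

So $Pu+Q=\nu$ for some $u\in\cC$, which is smooth by elliptic regularity. The metric $\tilde h=e^{2u}h$ has $\tilde s\geq0$ and $\tilde Q\geq0$. Hence $-\tilde\Delta\tilde s+\frac14\tilde s^2\geq0$. By the strong maximum principle, either $\tilde s>0$ or $\tilde s\equiv0$. The second case would give $6\Delta e^u=se^u>0$, which is impossible. Uniqueness follows from Lemma \ref{l:kernel} applied to $\tilde h$.
\end{proof}

The functions $v_m$ approximate Green's functions of the conformal Laplacian. Their use was suggested by the identity of Hang and Yang for the Paneitz operator of the logarithm of such a function \cite{HY}. Related positivity results on manifolds of dimension at least $5$ are proved in \cite{Li}.

\section{Characterization of compact strong HKT $8$-manifolds}\label{s:6}

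By Corollary \ref{c:tri}, the next theorem covers all compact strong HKT $8$-manifolds other than the hyper-K\"ahler ones and the local products listed there. When $b_1=0$, ``conical'' simply means ``not hyper-K\"ahler''.

\begin{theorem}\label{t:main}
A compact hypercomplex $8$-manifold $M$ admits a conical strong HKT metric if and only if the following conditions hold:
\begin{enumerate}
\item $M$ admits an HKT metric;
\item $M$ has an isometric Euler field;
\item the number $\cI(M)$ defined in \eqref{e:inv} vanishes.
\end{enumerate}
In this case the metric is unique up to a constant factor. It is a multiple of
\[
g=\alpha_0^2+\alpha_1^2+\alpha_2^2+\alpha_3^2+\tfrac16s\,h,
\]
where the Hopf structure satisfies $Q=|F|^2$. Its soliton potential is $f=\log s$.
\end{theorem}

\begin{proof}
Let $g$ be a conical strong HKT metric. Conditions (1) and (2) hold by definition. Rescale $g$ so that $|V|=1$. By Theorem \ref{t:structure}, $\lambda_1=-\frac12$ and the Euler field is $\xi=-V$. By Lemma \ref{l:p}, the volume form $\mu=e^{-2f}\vol_g$ is $G$-invariant, and by \eqref{e:lee}
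\[
D\mu=2(\theta-df)\otimes\mu=-4\xi^\flat\otimes\mu .
\]
So the Hopf structure of $\mu$ has $\alpha_a=\xi_a^\flat$, and $g=\sum\alpha_a^2+e^fh$. Proposition \ref{p:Q} gives $e^f=s/6$ and $Q=|F|^2$. In particular (3) holds.

Conversely, assume (1)--(3). Lemma \ref{l:positive} provides a Hopf structure with $s>0$. By (3), Theorem \ref{t:Q} applies with $\nu=|F|^2$. The Hopf structure of $e^{4u}\mu$ then has $\tilde s>0$ and $\tilde Q=e^{-4u}|F|_h^2=|F|^2_{\tilde h}$. By Proposition \ref{p:Q} it defines a strong HKT metric, and $\theta-d\log\tilde s=-2\tilde\alpha_0$ is parallel. Hence $f=\log\tilde s$ and $V=-\xi$, so the metric is conical.

Finally, the Euler field is unique. So two conical strong HKT metrics with $|V|=1$ come from volume forms $\mu$ and $e^{4u}\mu$, and both satisfy $Q=|F|^2$. Then $Pu=0$, and $u$ is constant by Lemma \ref{l:kernel}. A constant $u$ changes neither the $\alpha_a$ nor $s\,h$.
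\end{proof}

Over a smooth base, the criterion becomes a numerical one. Let $B$ be a compact simply connected anti-self-dual $4$-manifold with $s>0$. By the Weitzenb\"ock formula all its harmonic $2$-forms are anti-self-dual. Take $c\in H^2(B,\mathbb Z)$ and $t>0$. Let $M_{c,t}$ be the fibre product of the frame bundle of $\Lambda^+$ with the circle bundle of class $c$. It has a Hopf structure with $\alpha_0=t\vartheta$, where $\vartheta$ is a connection form and $d\vartheta/2\pi$ is the harmonic representative of $c$.

\begin{corollary}\label{c:smooth}
The hypercomplex manifold $M_{c,t}$ admits a conical strong HKT metric if and only if
\[
-t^2\,c^2[B]=4-b_2(B).
\]
\end{corollary}

\begin{proof}
Conditions (1) and (2) hold by Propositions \ref{p:hopf} and \ref{p:Q}. Since $W^+=0$, the Gauss--Bonnet and signature formulas give $\int_BQ=4\pi^2(2\chi+3\tau)=4\pi^2(4-b_2(B))$. Also $\int_B|F|^2=-4\pi^2t^2c^2[B]$.
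\end{proof}

\begin{remark}
Anti-self-dual metrics with $s>0$ exist on every $\#_m\overline{\mathbb{CP}}{}^2$ \cite{Le1}. For $m=1,2,3$ and any $c\neq0$, exactly one value of $t$ gives a strong HKT manifold. For $m=4$ and $c=0$, every value does. The relation $3c_1^2+2\chi+3\tau=0$, which singles out $\SU(3)$ in \cite{P2}, is the case $t^2=3$. The topological condition for $m=4$ was noticed in a related $7$-dimensional problem in \cite{P3}.
\end{remark}

\section{Examples and rational homotopy type}\label{s:7}

We recall some facts about a compact $3$-Sasakian $7$-manifold $S$.
\begin{itemize}
\item Its suitably normalized contact forms $\alpha_i$ and transverse fundamental forms $\sigma_i$ satisfy \eqref{e:hopf} with $\eta_i=0$ and $\kappa=4$. So $h$ is Einstein and $Q$ is a positive constant \cite[Chapter 13]{BG}.
\item Every harmonic $2$-form on $S$ is horizontal and anti-self-dual \cite{GS}.
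\item There are simply connected examples with any value of $b_2$ \cite{BGMR}.
\item There is a simply connected example $S(1,2,3)$ with $b_2=1$ and $H^4=\mathbb Z_{11}$, which is the quotient of $\SU(3)$ by a free circle action. The homogeneous example $\SU(3)/\operatorname{U}(1)$ has $b_2=1$ and $H^4=\mathbb Z_3$ \cite{BGM1}.
\end{itemize}
Hypercomplex structures on circle bundles over $S$ were studied in \cite{BGM2}, and HKT-Einstein metrics on some of them in \cite{Ma}.

\begin{theorem}\label{t:bundles}
Let $n\geq2$, and let $M$ be a principal $\mathbb T^{4n-7}$-bundle over a compact $3$-Sasakian $7$-manifold $S$, with non-zero real Chern class. Then $M$ admits a strong HKT structure.
\end{theorem}

\begin{proof}
Choose connection forms $\vartheta_0,\dots,\vartheta_{4n-8}$ for the circle factors, with harmonic curvatures and $d\vartheta_0\ne0$. For constants $t_b>0$ put
\[
\gamma_b=t_b\vartheta_b,\qquad F_b=d\gamma_b,\qquad\nu=\sum_b|F_b|^2 .
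\]
The ratios $t_b/t_0$ are arbitrary, and we fix the common scale by requiring $\int_S\nu=\int_SQ$.

Let $M_0\to S$ be the circle bundle which carries $\vartheta_0$. It has a Hopf structure with $\alpha_0=\gamma_0$. Solve $Pu+Q=\nu$ by Theorem \ref{t:Q}. Proposition \ref{p:Q}, applied to the Hopf structure of $e^{4u}\mu$, gives an HKT metric $g_0$ on $M_0$ with
\[
dH_0=(\nu-|F_0|^2)\vol_h=-\sum_{b\geq1}F_b\wedge F_b .
\]
On $M$ take $g=g_0+\sum_{b\geq1}\gamma_b^2$. Divide $\gamma_1,\dots,\gamma_{4n-8}$ into quadruples $(\gamma'_0,\dots,\gamma'_3)$, and for each quadruple add $\gamma'_0\wedge\gamma'_i+\gamma'_j\wedge\gamma'_k$ to the fundamental form $\omega_i$ of $g_0$. The $F_b$ have type $(1,1)$ for each $I_i$. So the resulting almost complex structures are integrable, and all three torsions equal
\[
H=H_0+\sum_{b\geq1}\gamma_b\wedge F_b .
\]
This form is closed.
\end{proof}

\begin{theorem}\label{t:examples}
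For every $n\geq2$ and $\ell\geq0$ there is a compact simply connected strong HKT manifold of dimension $4n$, with $b_2=\ell$, such that:
\begin{enumerate}
\item the soliton potential is not constant, and so the torsion is not Bismut parallel;
\item it is not a product of two HKT manifolds of positive dimension.
\end{enumerate}
For $n=2$ and $\ell=0$ the underlying manifold can be taken to be $\SU(3)$.
\end{theorem}

\begin{proof}
Choose a simply connected $S$ with $b_2(S)=4n-7+\ell$. If this number is $1$, take $S=S(1,2,3)$. Let the Chern classes of $M\to S$ be part of a basis of $H^2(S,\mathbb Z)$. By the homotopy sequence, $M$ is simply connected and $b_2(M)=\ell$. For $S(1,2,3)$ we get $M=\SU(3)$.

Give $M$ the structure of Theorem \ref{t:bundles}. The $F_b$ are orthogonal to $\omega_1$, so by \eqref{e:lee} the Lee form is pulled back from $M_0$. The horizontal lift of $\xi$ is parallel, by the criterion in the proof of Lemma \ref{l:p}. So are the vector fields dual to the $\gamma_b$ with $b\geq1$. Hence $V=-\xi$ and $f=\log\tilde s$, where $\tilde s$ is the scalar curvature of $e^{2u}h$. By \eqref{e:rot} we have $r=1$, the bundle $E_1$ is the horizontal lift of $TM_0$, and $E_0$ is spanned by parallel fields.

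(1) Suppose that $|F_0|$ is constant. By Lemma \ref{l:appendix}(2), $h$ is then locally a Fubini--Study metric. The transverse metric determines $S$ locally, so $S$ is locally isometric to $\SU(3)/\operatorname{U}(1)$. Both are compact and simply connected, so they are isometric, contrary to our choice of $S$. Hence $|F_0|$ is not constant. Taking the ratios $t_b/t_0$, $b\geq1$, small enough, we may assume that $\nu$ is not constant.

If $f$ were constant, then $u$ would be constant by Lemma \ref{l:appendix}(1). This would give $\nu=Q$, a constant.

(2) Suppose that $M$ is such a product. Both factors are compact, simply connected and strong HKT, and $A$ is the sum of the corresponding endomorphisms of the factors. A hyper-K\"ahler factor would be tangent to $E_0$, and hence flat, which is impossible. So each factor contributes a quaternionic line to the rank $8$ bundle $E_1$. By Theorem \ref{t:structure}, each of these lines is spanned by parallel fields. Then $TM$ is spanned by parallel fields, and $f$ is constant by Lemma \ref{l:p}(2). This contradicts (1).
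\end{proof}

\begin{remark}\label{r:sign}
The second statement of \cite[Theorem 5.4]{BFGV} asserts that $f$ is constant when $M$ is simply connected, $8$-dimensional and not hyper-K\"ahler. Its proof evaluates the differential of the transverse torsion $H^T=-Idf\wedge\omega_I^T$ as $-(\Delta f+2|df|^2)\vol^T$. However $H^T=-*df$, so the correct value is $-\Delta f\vol^T$. With this value, $dH=0$ reproduces the dilaton equation already used in that proof, and it puts no condition on $|df|$. The extra term comes from the sign in the trace formula for the Lee form; compare \eqref{e:lee}. The same sign explains why the Euler field is $-V$ here and $V$ there. Up to this sign, the other two statements of that theorem are contained in Theorem \ref{t:structure} and Corollary \ref{c:tri}.
\end{remark}

Let $N_0=S^5$, and let $N_\ell=\#_\ell(S^2\times S^3)$ for $\ell\geq1$.

\begin{theorem}\label{t:rational}
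A compact simply connected strong HKT $8$-manifold which is not hyper-K\"ahler has the rational homotopy type of $S^3\times N_\ell$, where $\ell=b_2(M)$. In particular it is formal. Every $\ell\geq0$ occurs.
\end{theorem}

\begin{proof}
The group $\SU(2)$ acts locally freely on $M$. Its homotopy quotient $N$ is simply connected and has the rational cohomology of the compact oriented $5$-orbifold $M/\SU(2)$. Up to homotopy, $M$ is a principal $\SU(2)$-bundle over $N$. By \eqref{e:H}, the closed form $H$ restricts to a volume form on each orbit. So the rational Euler class of this bundle vanishes, and $M$ is rationally equivalent to $S^3\times N$.

By Poincar\'e duality the Betti numbers of $N$ are $1,0,\ell,\ell,0,1$, and its rational cohomology ring is that of $N_\ell$. Simply connected spaces which satisfy rational Poincar\'e duality in dimension at most $6$ are formal \cite{NM}. So $N$ is rationally equivalent to $N_\ell$. The last statement is Theorem \ref{t:examples}.
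\end{proof}

\begin{remark}
Theorem \ref{t:main} does not list the diffeomorphism types in dimension $8$, since the relevant anti-self-dual orbifolds are not classified. We also do not know whether, in the simply connected non-hyper-K\"ahler case of dimension $8$, a constant potential forces the metric to be the bi-invariant one on $\SU(3)$.
\end{remark}

\appendix
\section{Transverse Einstein metrics}

For closed $4$-manifolds the two statements below go back to Obata \cite{Ob} and Sekigawa \cite{Se}. We check that they hold transversally. The proof of the second follows LeBrun \cite{Le2}.

\begin{lemma}\label{l:appendix}
Consider a Hopf structure for which $h$ is Einstein with $s>0$. Let $\phi\neq0$ be a closed horizontal anti-self-dual $2$-form.
\begin{enumerate}
\item If $u$ is basic and $e^{2u}h$ has constant scalar curvature, then $u$ is constant.
\item If $|\phi|$ is constant, then $h$ is locally homothetic to the Fubini--Study metric.
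\end{enumerate}
\end{lemma}

\begin{proof}
Here $\nabla$ is the Levi-Civita connection of $h$, and $W=W^-$ is viewed as a trace-free endomorphism of $\Lambda^-$. We use the Weitzenb\"ock formulas (see \cite{Le2})
\begin{equation}\label{e:weitz}
\nabla^*\nabla\phi=2W\phi-\tfrac s3\phi,\qquad\nabla^*\nabla W=-\tfrac s2W+6W^2-2|W|^2\Id .
\end{equation}

(1) Put $v=e^u$, and compute with $\tilde h=v^2h$. As $h$ is Einstein, $v\,\widetilde\Ric_0=-2(\widetilde{\operatorname{Hess}}\,v)_0$. The tensor $\widetilde\Ric_0$ is divergence-free, because $\tilde s$ is constant. So integration by parts gives $\int v|\widetilde\Ric_0|^2=0$, for the volume form of the new Hopf structure. Thus $\tilde h$ is Einstein, and the Hessian of $v$ is pure trace. The Ricci identity then gives $W(\cdot,\cdot)\grad v=0$. Non-zero anti-self-dual forms are non-degenerate, so $W=0$ wherever $dv\neq0$. If $v$ is not constant, then $W\equiv0$, because Einstein metrics are analytic. The first formula in \eqref{e:weitz} then forces $\phi=0$, a contradiction.

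(2) Normalize $|\phi|=1$ and put $w=\langle W\phi,\phi\rangle$. By \eqref{e:weitz}, $w=\frac s6+\frac12|\nabla\phi|^2>0$. As $\phi$ is a constant multiple of an almost K\"ahler form, we have $\sum_a\nabla_{e_a}\phi\otimes\nabla_{e_a}\phi=\frac12|\nabla\phi|^2\Id_{\phi^\perp}$. Therefore
\[
\langle W,\nabla^*\nabla(\phi\otimes\phi)\rangle=4|W\phi|^2-\tfrac23sw+w|\nabla\phi|^2 .
\]
Integrate, and use the second formula in \eqref{e:weitz}. Since $W$ is trace-free, $|W|^2-|W\phi|^2\geq\frac12w^2$. We obtain
\[
0=\int\Big(2|W|^2-2|W\phi|^2-\tfrac s6w+w|\nabla\phi|^2\Big)\geq\tfrac32\int w|\nabla\phi|^2 .
\]
So $\phi$ is parallel, and $h$ is K\"ahler--Einstein for the opposite orientation. Its Bochner tensor is $W^+=0$. Hence it has constant positive holomorphic sectional curvature.
\end{proof}

\end{document}
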